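\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\ord{\operatorname{ord}}
\def\eps{\varepsilon}

\title[Algebraic independence in several bases]
{An algebraic independence theorem for $q$-difference equations in several bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that formal solutions of linear $q$-difference equations, attached to any
number of pairwise multiplicatively independent values of $q$, are algebraically
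independent unless one of them is rational. More precisely, the corresponding rings of
solutions are linearly disjoint, and nonlinear equations are allowed for one value of
$q$. No assumption is made on the moduli of these values. The proof combines estimates of
Maillet-Malgrange type, at all places of a finitely generated field, with bounds for
greatest common divisors. We apply the theorem to partial theta series and to
$q$-Catalan series.
\end{abstract}

\maketitle

\section*{Introduction}

In 1992, J.-P. B\'ezivin and A. Boutabaa \cite{BB} proved that a power series
satisfying a linear $q_1$-difference equation and a linear $q_2$-difference equation over
a number field, with $q_1$ and $q_2$ multiplicatively independent, is rational.
R. Sch\"afke and M. Singer \cite{SS} gave a unified treatment of this statement and of its
analogues for shift and Mahler equations. Later B. Adamczewski, T. Dreyfus,
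C. Hardouin and M. Wibmer \cite{ADHW} used parametrized Galois theory to show that
\emph{two} transcendental solutions, attached to two independent operators, are
algebraically independent.

This leaves the problem of three or more operators. For Mahler equations with algebraic
coefficients it was solved by B. Adamczewski and C. Faverjon \cite{AF}. Their proof
goes through the algebraic independence of special values, by a method specific to
Mahler equations. For $q$-difference equations the problem has, to our knowledge,
remained open. In this paper we solve it:

\begin{thm}\label{thm:intro}
Let $r\geq2$ and let $q_1,\dots,q_r\in\C^*$ be pairwise multiplicatively independent.
For each $i$, let $f_i\in\C[[x]]$ be a nonrational solution of a nontrivial linear
$q_i$-difference equation over $\C(x)$. Then $f_1,\dots,f_r$ are algebraically
independent over $\C(x)$.
\end{thm}

Only pairwise independence is required, so the theorem applies to the bases $2,3,6$.
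The main result (Theorem \ref{thm:main}) is stronger. It allows any number of series in
each base, and shows that all their algebraic relations come from relations within a
single base. It also allows nonlinear equations in one of the bases.

The proof runs as follows. A relation between different bases produces a series $g$ which
satisfies a Riccati system in one base and an algebraic equation in another. The
Riccati system forces the $n$-th Hankel determinant of $g$ to be smaller than $e^{-cn^3}$
at some places. On the other hand, the two equations have few small divisors in common,
so that this determinant has height $o(n^3)$. The product formula then shows that $g$ is
rational. This last step follows the Borel-Dwork method \cite{Dw}; Hankel determinants of
cubic logarithmic size were used for $q$-series by B\'ezivin \cite{Be}.

\section{Linear disjointness for pairwise independent bases}

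Let $K$ be an algebraically closed field of characteristic zero. We set
$$
\cP=\bigcup_{e\geq1}K((x^{1/e}))\,,\qquad K_0=\bigcup_{e\geq1}K(x^{1/e})\,.
$$
For each $q\in K^*$ we fix a compatible system of powers $q^a$, $a\in\Q$, and we denote by
$\sigma_q$ the automorphism $\sum c_ax^a\mapsto\sum c_aq^ax^a$ of $\cP$. These automorphisms
commute. We call $q$ and $q'$ \emph{independent} if $q^aq'^b\neq1$ for every nonzero
$(a,b)\in\Z^2$. The same then holds for every nonzero $(a,b)\in\Q^2$, and neither $q$ nor
$q'$ is a root of unity.

\subsection{The case of two series}

\begin{defn}
A series $f\in\cP$ is \emph{$q$-holonomic} if the $\sigma_q^jf$, $j\in\Z$, span a finite
dimensional $K_0$-vector space. It is \emph{$q$-algebraic} if they generate a field of
finite transcendence degree over $K_0$.
\end{defn}

Equivalently, $f$ satisfies a nontrivial linear (resp.\ algebraic) $q$-difference equation
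over $K_0$. The $q$-holonomic series form a $K_0$-algebra $\cH_q$, with fraction field
$\cQ_q$. The $q$-algebraic series form a field $\cA_q$, which contains $\cQ_q$ and all
algebraic series. All three are stable under every $\sigma_{q'}^{\pm1}$.

In this notation, it is proved in \cite{ADHW} that two transcendental series
$f_0\in\cA_{q_0}$ and $f_1\in\cH_{q_1}$ are algebraically independent, when $K=\C$ and
$q_0,q_1$ are independent and are not both algebraic numbers with all conjugates of
modulus $1$. We will not use this result.

\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
Let $q_0,q_1,\dots,q_r\in K^*$ be pairwise independent. Then the multiplication map
$$
\cA_{q_0}\otimes_{K_0}\cQ_{q_1}\otimes_{K_0}\dots\otimes_{K_0}\cQ_{q_r}\longrightarrow\cP
$$
is injective.
\end{thm}

A second nonlinear factor cannot be allowed in general, since $e^x\in\cA_2\cap\cA_3$.
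For Laurent series we obtain:

\begin{cor}\label{cor:pure}
Let $q_0,\dots,q_r$ be pairwise independent. Let $\mathbf f_0$ be a finite family in
$\cA_{q_0}\cap K((x))$ and, for $1\leq i\leq r$, let $\mathbf f_i$ be a finite family in
$\cQ_{q_i}\cap K((x))$. The ideal of algebraic relations of
$(\mathbf f_0,\dots,\mathbf f_r)$ over $K(x)$ is generated by the relations of the
separate families. Moreover, for $i\geq1$, every nonrational member of $\mathbf f_i$ is
transcendental.
\end{cor}

\subsection{When a series satisfies equations in two bases}

Theorem \ref{thm:main} rests on two statements. The first is a rationality criterion for
nonlinear equations.

\begin{thm}\label{thm:hankel}
Let $q_1,q_2$ be independent and let
$g=\sum_{n\geq0}a_nx^n\in\cA_{q_1}\cap\cA_{q_2}$. Then $q_1,q_2$ and all the $a_n$ belong
to a finitely generated subfield of $K$. For any such subfield $k$, the following hold.
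\begin{enumerate}
\item The series $g$ has a positive radius of convergence for every absolute value of $k$
with $|q_1|\neq1$.
\item Set $H_n=\det(a_{i+j+1})_{0\leq i,j<n}$. If $\limsup_n|H_n|^{1/n^3}<1$ for every
absolute value of $k$ with $|q_1|\neq1$, then $g\in K(x)$.
\end{enumerate}
\end{thm}

The second concerns Riccati systems. We call \emph{$q$-Riccati space} a finite
dimensional $K_0$-subspace $P\subset\cP$ such that $1\in P$ and
$\rho\,\sigma_q(P)=P$ for some $\rho\in\cP^*$.

\begin{prop}\label{prop:riccati}
If $q$ and $q'$ are independent, the only $q$-Riccati space contained in $\cA_{q'}$ is $K_0$.
\end{prop}

\section{Examples}

Let $S=\{2,3,5,6,7,10,\dots\}$ be the set of integers greater than $1$ which are not
perfect powers. Its elements are pairwise independent.

\subsection{Partial theta series}

The series $\Theta_q=\sum_{n\geq0}q^{n(n-1)/2}x^n$ satisfies
$\Theta_q=1+x\,\sigma_q\Theta_q$, so it is $q$-holonomic. So are its derivatives, because
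$x\frac{d}{dx}$ commutes with $\sigma_q$. For $q\in S$ the series diverges, hence it is not
rational, and by \cite{ADH} it satisfies no algebraic differential equation. Corollary
\ref{cor:pure} shows that the whole family of derivatives
$\Theta_q^{(j)}$, for $q\in S$ and $j\geq0$, is algebraically independent over $\C(x)$.

\subsection{The $q$-Catalan series}

The generating series $C_q$ of Carlitz's $q$-Catalan numbers is defined by the nonlinear
equation $C_q=1+x\,C_q\,\sigma_qC_q$. For $q\in S$, there is a unique $y\in1+x\Q[[x]]$ with
$\sigma_qy=C_qy$, and it satisfies $\sigma_qy=y+x\sigma_q^2y$. Hence $C_q\in\cQ_q$. The
$n$-th coefficient of $C_q$ is at least $q^{n(n-1)/2}$, so $C_q$ is not rational.
Therefore the series $C_q$, $q\in S$, are algebraically independent over $\C(x)$.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:hankel}}

We use two diophantine results. The first one extends the bound of Bugeaud, Corvaja and
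Zannier \cite{BCZ} for $\gcd(a^n-1,b^n-1)$.

\begin{thm}[{\cite[Prop.~2]{CZ}}]\label{thm:CZ}
Let $\Delta$ be a finitely generated multiplicative subgroup of a number field and let
$\eta>0$. For all but finitely many multiplicatively independent pairs
$(\alpha,\beta)\in\Delta^2$,
$$
\sum_v\min\left(\log^+\frac1{|\alpha-1|_v},\log^+\frac1{|\beta-1|_v}\right)
\leq\eta\max(h(\alpha),h(\beta))\,.
$$
Here $v$ runs over all places, normalized as in the definition of the Weil height $h$.
\end{thm}

\begin{thm}[\cite{Mau} over $\overline\Q$, \cite{BMZ} over $\C$]\label{thm:maurin}
An irreducible curve in $(\C^*)^\nu$, not contained in a proper algebraic subgroup,
has only finitely many points whose coordinates satisfy two independent multiplicative
relations.
\end{thm}

\subsubsection*{Step 1. The Newton polygons are horizontal}

Let $q$ be one of $q_1,q_2$, let $q'$ be the other one, and write $\sigma,\sigma'$ for the
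corresponding operators. Let $d$ be the least integer such that $g,\dots,\sigma^dg$ are
algebraically dependent over $K(x)$, and let $F\in K[x,w_0,\dots,w_d]$ be their irreducible
relation. The linearized operator is
$$
\cF=\sum_{j=0}^dp_j\sigma^j\,,\qquad
p_j=\frac{\partial F}{\partial w_j}(x,g,\dots,\sigma^dg)\,.
$$
By minimality $F$ involves $w_0$ and $w_d$, and it generates the ideal of relations.
Hence $p_0p_d\neq0$. We claim that
\begin{equation}\label{eq:flat}
\ord p_0=\ord p_d=\min_j\ord p_j\,.
\end{equation}
This is a nonlinear counterpart of the regularity of consistent linear systems in \cite{SS}.

There are finite sets $I,J\subset\Z$ such that every $\sigma^ag$ is algebraic over
$K_0(\sigma^ig:i\in I)$ and every $\sigma'^bg$ is algebraic over $K_0(\sigma'^jg:j\in J)$.
The field $L=K_0(\sigma^a\sigma'^bg:a,b\in\Z)$ is then algebraic over
$K_0(\sigma^i\sigma'^jg:i\in I,j\in J)$. So $V=\cP\otimes_L\Omega_{L/K_0}$ is a finite
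dimensional $\cP$-vector space, on which $\sigma$ and $\sigma'$ act as commuting semilinear
bijections. Let $\omega\in V$ be the differential of $g$. The elements
$\omega,\dots,\sigma^{d-1}\omega$ are linearly independent and $\cF\omega=0$. Thus they
span a $\sigma$-submodule $W\simeq\cP[\sigma]/\cP[\sigma]\cF$.

Suppose that \eqref{eq:flat} fails. Then, for some nonzero $\lambda\in\Q$, the minimum
$\kappa$ of the numbers $\ord p_j+j\lambda$ is attained at least twice. Let $\chi(T)$ be the
coefficient of $x^\kappa$ in $\sum_jp_jq^{\lambda j(j-1)/2}x^{j\lambda}T^j$. It has a nonzero
root $c$, which we can choose so that $\chi(cq^a)\neq0$ for all rational $a>0$. Let
$E(c)=\cP\mathbf e$ be the $\sigma$-module defined by
$\sigma\mathbf e=cx^\lambda\mathbf e$. For $u=1+\sum_{a>0}u_ax^a$, with exponents in
$\Z+\lambda\Z$, we have
$$
\cF(u\mathbf e)=\sum_jp_jq^{\lambda j(j-1)/2}x^{j\lambda}c^j\sigma^j(u)\,\mathbf e\,.
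$$
The coefficient of $x^{\kappa+a}$ is $\chi(cq^a)u_a$ plus terms involving earlier
coefficients of $u$. We can therefore solve $\cF(u\mathbf e)=0$, and
$\omega\mapsto u\mathbf e$ makes $E(c)$ a quotient of $W$.

Now $\sigma'$ transforms a subquotient of $V$ isomorphic to $E(c)$ into one isomorphic to
$E(cq'^\lambda)$. Hence all the $E(cq'^{n\lambda})$, $n\geq0$, are subquotients of $V$.
Comparing leading coefficients shows that $E(c)\simeq E(c')$ implies $c'/c\in q^\Q$. Since
$q,q'$ are independent, these subquotients are pairwise nonisomorphic. This contradicts the
Jordan-H\"older theorem and proves \eqref{eq:flat}.

\subsubsection*{Step 2. Recurrences and majorants}

The following reduction is that of Malgrange \cite{Mal}. It was carried over to
$q$-difference equations by Zhang \cite{Zh} in the complex case and by Di~Vizio \cite{DV}
in the ultrametric case. Given \eqref{eq:flat}, assertion (1) is a case of their theorems.
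We give the argument because we need to know how the bounds depend on the absolute value.

Let $l$ be the common value in \eqref{eq:flat}, and let $\Lambda(T)$ be the coefficient of
$x^l$ in $\sum p_jT^j$. Then $\deg\Lambda=d$ and $\Lambda(0)\neq0$. Take $N>l$ such that
$\Lambda(q^n)\neq0$ for all $n>N$, and write $g=g_N+x^N\psi$, with
$\psi=\sum_{m\geq1}\psi_mx^m$ and $\psi_m=a_{N+m}$. We expand
$F(x,g,\dots,\sigma^dg)=0$ around $g_N$, as a polynomial in the $\sigma^j\psi$. The linear
part is $x^{N+l}\Lambda(q^N\sigma)\psi$ plus terms whose coefficients are divisible by
$x^{N+l+1}$. The nonlinear terms have coefficients divisible by $x^{2N}$. Since
$\psi(0)=0$, the constant term is divisible by $x^{N+l+1}$ too. Hence
$\Lambda(q^N\sigma)\psi=xG(x,\psi,\dots,\sigma^d\psi)$ for some polynomial $G$.

Doing this for both bases, with the same $N$, we get
\begin{equation}\label{eq:rec}
\Lambda_i(q_i^{N+m})\,\psi_m=[x^{m-1}]\,G_i(x,\psi,\dots,\sigma_{q_i}^{d_i}\psi)
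\qquad(i=1,2;\ m\geq1)\,,
\end{equation}
where $[x^{m-1}]$ denotes the coefficient of $x^{m-1}$. In particular the $a_n$ lie in a
finitely generated field. It is harmless to enlarge $k$, since absolute values extend to
finitely generated extensions and the hypothesis in (2) passes to them. We assume that $k$
contains the coefficients of $G_i$ and $\Lambda_i$ and the roots of $\Lambda_i$.

Fix an absolute value of $k$. If $|q_1|=|q_2|=1$, we set
$$
b_m=|\psi_m|\,,\qquad\eps_m=\max_{i=1,2}|\Lambda_i(q_i^{N+m})|\,.
$$
Otherwise we choose $i$ with $|q_i|\neq1$ and we set
$$
b_m=\max(1,|q_i|)^{d_im}|\psi_m|\,,\qquad
\eps_m=\max(1,|q_i|)^{-d_im}|\Lambda_i(q_i^{N+m})|\,.
$$
In the second case $\eps_m$ has a positive limit, by \eqref{eq:flat}, so that
$\inf\eps_m>0$. Let $G^*(x,y)$ be the sum of the polynomials obtained from $G_1$ and $G_2$
by replacing each coefficient by its absolute value and each $w_j$ by $y$. In both cases
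\eqref{eq:rec} gives
\begin{equation}\label{eq:maj}
\eps_mb_m\leq[x^{m-1}]\,G^*\Big(x,\sum_{j\geq1}b_jx^j\Big)\,.
\end{equation}
For an ultrametric absolute value, all the sums on the right can be replaced by maxima.

Let $\Gamma$ be the maximum of $1$ and of the absolute values of the coefficients of
$G_1,G_2$. A nonnegative sequence satisfying \eqref{eq:maj} with all $\eps_m=1$ is bounded by
$C^m$. In the ultrametric case this holds with $C=\Gamma$, by induction. In the archimedean
case, compare the sequence with the analytic solution of $y=xG^*(x,y)$: this gives
$C=C_0\Gamma$, where $C_0$ depends only on the monomials occurring in $G_1,G_2$. If
$\inf\eps_m>0$, we can absorb this infimum into $G^*$. This proves (1).

In general, put $D_m=\prod_{j\leq m}\max(1,1/\eps_j)^{\lfloor m/j\rfloor}$. Then
$D_{m_1}\cdots D_{m_s}\leq D_{m-1}\leq\eps_mD_m$ whenever $m_1+\dots+m_s\leq m-1$. So
$b_m/D_m$ satisfies \eqref{eq:maj} with all $\eps_m=1$, and
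\begin{equation}\label{eq:bound}
\log|\psi_m|\leq m\Big(\log C+\sum_{j\leq m}\frac1j\log^+\frac1{\eps_j}\Big)\,.
\end{equation}

\subsubsection*{Step 3. A product formula on $k$}

We use an elementary version of Moriwaki's heights \cite{Mo}. Let $t=(t_1,\dots,t_s)$,
$s\geq0$, be a transcendence basis of $k$ over $\Q$. We take $t_1=q_1$ if $q_1$ is
transcendental, and $t_1=q_2$ if $q_2$ alone is transcendental. Let
$\T=\{|t_j|=\tau_j\}\subset\C^s$, with all $\tau_j>1$, and equip it with its Haar probability
measure. We consider three types of absolute values on $\Q(t)$:
\begin{enumerate}
\item[(a)] those given by the points of $\T$ with algebraically independent coordinates,
which form a set of full measure;
\item[(b)] the $p$-adic Gauss norms, each with mass $1$;
\item[(c)] for each nonconstant irreducible $\pi\in\Z[t]$, up to sign, the $\pi$-adic
absolute value with $\log|\pi|_\pi=-\int_\T\log|\pi|$, with mass $1$.
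\end{enumerate}
The integral in (c) is positive: it is at least the logarithm of the modulus on $\T$ of any
term of $\pi$ at a vertex of its Newton polytope.

We replace each of these absolute values by the $[k:\Q(t)]$ embeddings of $k$ into an
algebraic closure of the corresponding completion, sharing the mass equally. We obtain a
measure space $\cM$ of absolute values of $k$, which we call places. For $a\in k^*$, the
function $\log|a|$ is integrable and vanishes at all but finitely many ultrametric places.
Factoring the norm of $a$ into irreducible elements of $\Z[t]$ gives
\begin{equation}\label{eq:product}
\int_\cM\log|a|=0\,.
\end{equation}
On a number field contained in $k$, the places of type (c) are trivial and the others induce
the usual normalized places. The set $\{|q_1|\neq1\}$ has positive measure. Indeed it
contains all places of type (a) if $q_1$ is transcendental, and otherwise we can apply
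Kronecker's theorem.

Finally we choose the radii $\tau_j$ so that the roots and the leading coefficients of
$\Lambda_1,\Lambda_2$, together with their inverses, are bounded on the places of type (a).
It suffices that a common denominator of their characteristic polynomials over $\Q(t)$ has
no zero on $\T$. This holds for radii at which one of its monomials dominates the sum of the
others.

From now on $C\geq1$ denotes various functions on $\cM$, independent of $m$ and $n$, with
$\log C$ integrable. The constant in \eqref{eq:bound} is such a function.

\subsubsection*{Step 4. The common small divisors}

We prove that
\begin{equation}\label{eq:small}
\int_\cM\log^+\frac1{\eps_m}=o(m)\,.
\end{equation}
Each of these integrals is finite. Let $\cM_1=\{|q_1|=|q_2|=1\}$.

Outside $\cM_1$ there are finitely many ultrametric places, and $\inf\eps_m>0$ at each of
them. At the archimedean places outside $\cM_1$, we define $\eps_m$ using the index $i$ with
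$q_i=t_1$, if there is one; if not, $q_1$ and $q_2$ are algebraic. In both cases the chosen
$|q_i|$ takes finitely many values. By the choice of $\T$, the function $1/\eps_m$ is
uniformly bounded there for large $m$. So $\cM\setminus\cM_1$ contributes $O(1)$.

On $\cM_1$, put $n=N+m$. For a root $u_1$ of $\Lambda_1$ and a root $u_2$ of $\Lambda_2$, let
$$
\gamma_n=\min_{i=1,2}\log^+\frac1{|q_i^n-u_i|}\,.
$$
Then $\log^+(1/\eps_m)$ is at most $\log C$ plus the sum of the $\gamma_n$ over all pairs of
roots, counted with multiplicity. So we fix $u_1,u_2$ and we show that
$\int_{\cM_1}\gamma_n=o(n)$.

The elements $q_1^n/u_1$ and $q_2^n/u_2$ are multiplicatively independent for all $n$ beyond
some $n_0>N$. Indeed, their exterior product in $\bigwedge^2(k^*\otimes\Q)$ is a polynomial in
$n$ with leading coefficient $q_1\wedge q_2\neq0$. If $q_1,q_2,u_1,u_2$ are all algebraic,
Theorem \ref{thm:CZ} gives the estimate. Assume that one of them is transcendental. We show
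that the integral is then bounded for large $n$.

\smallskip
\emph{Places of type (c).} For a similar use of unlikely intersections, see \cite{Os}. At a
fixed place of type (c) in $\cM_1$, the sequence $\gamma_n$ is bounded. To see this, note that
the residue characteristic is zero. Thus $|q_1^j-1|$ is either $1$ or $|q_1^e-1|$, where $e$
is the order of the residue of $q_1$, if that order is finite. Hence
$\eta=\inf_{j\geq1}|q_1^j-1|$ is positive, and $|q_1^n-u_1|<\eta$ for at most one $n$.

It is therefore enough to show that only finitely many of these places have $\gamma_n>0$ for
some $n>n_0$. Let $z=(z_1,\dots,z_\nu)$ be a basis, modulo torsion, of the group generated by
$q_1,q_2,u_1,u_2$. We discard the finitely many places where some $z_j$ is not a unit. At the
other places in question, the residue of $z$ satisfies two independent multiplicative
relations.

Each such place lies above a polynomial $\pi$ involving some variable $t_j$. It is then
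trivial on the algebraic closure $k_j$ of $\Q(t_i:i\neq j)$ in $k$. So it is a closed point of
the geometrically irreducible curve over $k_j$ with function field $k$. If $z$ is constant on
this curve, its residue satisfies no relation. Otherwise, embed $k_j$ in $\C$. The map $z$
has finite fibers and its image is a curve satisfying the hypothesis of Theorem
\ref{thm:maurin}. This gives finitely many places for each $j$.

\smallskip
\emph{Places of types (a) and (b).} Choose $i$ such that either $q_i=t_1$, or $q_i$ is
algebraic and $u_i$ is transcendental. Let $M\in\Z[t,T]$ be irreducible with $M(t,u_i)=0$.
Since $T-u_i$ divides $M$ in $k[T]$, we have
$$
|M(t,q_i^n)|\leq C\,|q_i^n-u_i|\quad\hbox{on }\cM_1\,.
$$
So it suffices to bound the integral of $\log^+(1/|M(t,q_i^n)|)$.

Suppose that $q_i=t_1$. Then $\cM_1$ has no place of type (a). For $n>\deg_{t_1}M$, the
polynomial $M(t,t_1^n)$ has the same nonzero coefficients as $M$, so all its Gauss norms
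are $1$.

Suppose that $q_i$ is algebraic, and write $M=\sum_\alpha M_\alpha(T)t^\alpha$. As $M$ is
irreducible and $u_i$ is transcendental, the $M_\alpha$ have no common root. A B\'ezout
identity in $\Q[T]$ gives $\max_\alpha|M_\alpha(q_i^n)|\geq1/C$ on $\cM_1$. At a place of
type (b) this maximum is $|M(t,q_i^n)|$. For type (a), the complex polynomials $M(t,c)$, with
$|c|=1$, form a compact family of nonzero polynomials of bounded degree. In bounded degree
the Mahler measure is comparable to the largest coefficient, so
$\int_\T\log^+(1/|M(t,c)|)$ is bounded on this family. We apply this to the conjugates $c$ of
$q_i^n$ of modulus $1$. This completes the proof of \eqref{eq:small}.

\subsubsection*{Step 5. Conclusion}

By \eqref{eq:bound}, we have $\log|a_m|\leq mB_n$ for $1\leq m\leq2n$, where
$$
B_n=\log C+\sum_{j\leq2n}\frac1j\log^+\frac1{\eps_j}\,.
$$
By \eqref{eq:small}, $\int_\cM B_n=o(n)$. In each term of the determinant $H_n$ the indices
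add up to $n^2$. Hence $\log^+|H_n|\leq n^2B_n$, with an extra term $\log n!$ at the
archimedean places. If $H_n\neq0$, the product formula \eqref{eq:product} gives
$$
\int_\cM\log^+\frac1{|H_n|}=\int_\cM\log^+|H_n|=o(n^3)\,.
$$
Under the hypothesis of (2), $\liminf n^{-3}\log^+(1/|H_n|)$ is positive on a set of positive
measure. By Fatou's lemma, $H_n\neq0$ for only finitely many $n$. Kronecker's criterion shows
that $g$ is rational. \qed

\subsection{Proof of Proposition \ref{prop:riccati}}

Let $P\subset\cA_{q'}$ be a $q$-Riccati space, and let $\mathbf g$ be the column vector of a
basis $g_1=1,g_2,\dots,g_m$ of $P$. Then $\rho\,\sigma_q\mathbf g=A\mathbf g$ with
$A\in GL_m(K_0)$. We take a suitable $x^{1/e}$ as new variable, which replaces $q,q'$ by
$q^{1/e},q'^{1/e}$. We then multiply $g_2,\dots,g_m$ by powers of $x$, and $\rho$ by a
polynomial. Thus we may assume that $g_j\in K[[x]]$ and that $A$ has polynomial entries. Note
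that $\rho$ is the first entry of $A\mathbf g$.

The field $K_0(P)$ is stable under $\sigma_q^{\pm1}$, so each $g_j$ belongs to
$\cA_q\cap\cA_{q'}$. We apply Theorem \ref{thm:hankel} with $(q_1,q_2)=(q,q')$ and with a
field $k$ containing the coefficients of $A$ and of all the $g_j$. Fix an absolute value of
$k$ with $|q|\neq1$. Since $\mathbf g$ satisfies a system of the same form for
$\sigma_q^{-1}$, we may suppose $|q|>1$.

By assertion (1) the $g_j$ converge, hence so does $\rho$. Write $\rho=cx^au(x)$ with
$u(0)=1$. The product $v=\prod_{j\geq1}u(q^{-j}x)$ converges near $0$ and
$\sigma_qv=uv$. So the convergent vector $\mathbf y=v\mathbf g$ satisfies the linear system
$$
\mathbf y(qx)=c^{-1}x^{-a}A(x)\mathbf y(x)\,.
$$
Let $\|\mathbf y\|_R$ be the largest of the sums $\sum_n|y_n|R^n$, over the entries
$\sum y_nx^n$ of $\mathbf y$. The system shows that $\|\mathbf y\|_R$ is finite for all $R$,
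and that $\|\mathbf y\|_{|q|R}\leq c_1R^{c_2}\|\mathbf y\|_R$ for $R\geq1$. Therefore
$\log\|\mathbf y\|_R=O((\log R)^2)$. Taking $\log R$ proportional to $n$, we see that the
coefficients of $\mathbf y$ are $O(e^{-c_3n^2})$, for some $c_3>0$. In particular this holds
for its first entry $v=\sum v_nx^n$.

Let $g=\sum a_nx^n$ be one of the $g_j$ and let $y=vg=\sum y_nx^n$. We have
$$
v(x)v(z)\sum_{i,j\geq0}a_{i+j+1}x^iz^j=\frac{y(x)v(z)-y(z)v(x)}{x-z}
=\sum_{i,j\geq0}\beta_{ij}x^iz^j\,,
$$
where
$$
\beta_{ij}=\sum_{l=0}^{\min(i,j)}\left(y_{i+j+1-l}\,v_l-y_l\,v_{i+j+1-l}\right)
=O(e^{-c_3i^2})\,,
$$
uniformly in $j$. Since $v(0)=1$, multiplication by $v(x)v(z)$ acts on the matrix of
coefficients by unitriangular row and column operations. Hence
$H_n=\det(\beta_{ij})_{0\leq i,j<n}$ and
$$
\log|H_n|\leq-c_3\sum_{i<n}i^2+O(n\log n)\,.
$$
By assertion (2), every $g_j$ is rational. So $P=K_0$. \qed

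\subsection{Proof of Theorem \ref{thm:main}}

The passage to several bases uses fields of definition, in the manner of canonical base
arguments in model theory. We need two lemmas.

\begin{lem}\label{lem:plucker}
Let $\cB$ be a field with $K_0\subset\cB\subset\cP$ and $\sigma_q\cB=\cB$. If $\cQ_q$ and
$\cB$ are not linearly disjoint over $K_0$, then $\cB$ contains a $q$-Riccati space
different from $K_0$.
\end{lem}

\begin{proof}
The ring $\cH_q$ is not linearly disjoint from $\cB$, and it is a directed union of finite
dimensional $\sigma_q$-stable spaces. So there is a column vector $\mathbf f$, with
$\sigma_q\mathbf f=A\mathbf f$ and $A\in GL_m(K_0)$, whose entries are linearly independent
over $K_0$ but not over $\cB$. Let $W\subset\cB^m$ be the space of row vectors $b$ with
$b\mathbf f=0$, and let $d\geq1$ be its dimension. Then $\sigma_q(W)A=W$.

Let $p$ be the Pl\"ucker vector of $W$, normalized so that one coordinate is $1$. We have
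$\rho\,\sigma_q(p)\bigwedge^dA=p$ for some $\rho\in\cB^*$. So the coordinates of $p$ span a
$q$-Riccati space. If this space were $K_0$, then $W$ would have a basis in $K_0^m$, which is
impossible.
\end{proof}

\begin{lem}\label{lem:smallest}
Let $\cQ,\cB\subset\cP$ be fields which are linearly disjoint over $K_0$, and let
$L\subset\cQ\cB$ be a finitely generated extension of $K_0$. Among the fields $E$ with
$K_0\subset E\subset\cQ$ and $L\subset E\cB$, there is a smallest one. It has finite
transcendence degree over $K_0$.
\end{lem}

\begin{proof}
By taking composita we reduce to $L=K_0(h)$. Consider the nonzero $\cQ$-subspace
$$
I=\{(a,b)\in(\cQ\otimes\cB)^2:a=hb\}
$$
of $\cQ\otimes\cB^2$. If $h=a_0/b_0$ with $a_0,b_0\in E\otimes\cB$, then $I$ is the kernel of
$(a,b)\mapsto ab_0-ba_0$, so it is defined over $E$. Conversely, if $I$ is defined over $E$,
any nonzero element of $I\cap(E\otimes\cB^2)$ shows that $h\in E\cB$. A subspace has a
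smallest field of definition containing $K_0$ \cite[Ch.~II, \S8]{Bou}, which proves the first
assertion. The second holds because $h\in E\cB$ for some finitely generated extension $E$ of
$K_0$.
\end{proof}

Let $\cB_j$ be the compositum of $\cA_{q_0},\cQ_{q_1},\dots,\cQ_{q_j}$. We prove by induction
on $r$ that $\cQ_{q_r}$ and $\cB_{r-1}$ are linearly disjoint over $K_0$, which gives the
theorem. For $r=1$ this follows from Lemma \ref{lem:plucker} and Proposition
\ref{prop:riccati}. In particular
\begin{equation}\label{eq:inter}
\cQ_q\cap\cA_{q'}=K_0\quad\hbox{whenever $q$ and $q'$ are independent.}
\end{equation}

Suppose that the assertion fails for $r\geq2$, and write $\sigma=\sigma_{q_r}$. By Lemma
\ref{lem:plucker}, the field $\cB_{r-1}$ contains a $q_r$-Riccati space $P\neq K_0$. The field
$L=K_0(P)$ is generated by the ratios of elements of $P$, so $\sigma L=L$.

Assume that $L\subset\cB_j=\cQ_{q_j}\cB_{j-1}$ for some $j$ with $1\leq j<r$. By the induction
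hypothesis, Lemma \ref{lem:smallest} applies. Let $E\subset\cQ_{q_j}$ be the smallest field
containing $K_0$ with $L\subset E\cB_{j-1}$. The automorphism $\sigma$ preserves $L$,
$\cQ_{q_j}$ and $\cB_{j-1}$, hence it preserves $E$. Since $E$ has finite transcendence
degree, all its elements are $q_r$-algebraic. By \eqref{eq:inter} we get $E=K_0$, that is,
$L\subset\cB_{j-1}$.

Repeating this argument for $j=r-1,\dots,1$, we find $P\subset\cB_0=\cA_{q_0}$. This
contradicts Proposition \ref{prop:riccati}. \qed

\subsection{Proof of Corollary \ref{cor:pure} and of Theorem \ref{thm:intro}}

The fields $K((x))$ and $K_0$ are linearly disjoint over $K(x)$. Hence
$K_0\otimes_{K(x)}K(x)[\mathbf f_i]$ embeds into $\cA_{q_0}$ for $i=0$, and into $\cQ_{q_i}$
for $i\geq1$. By Theorem \ref{thm:main}, the tensor product over $K(x)$ of the algebras
$K(x)[\mathbf f_i]$ embeds into $K((x))$. This is the assertion on relations. If a member of
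$\mathbf f_i$, $i\geq1$, is algebraic, it belongs to $\cA_{q_0}$. By \eqref{eq:inter} it then
lies in $K_0\cap K((x))=K(x)$.

For Theorem \ref{thm:intro}, note that each $q_i$ is multiplicatively dependent with at most
one prime number. We take for $q_0$ any other prime, and we apply the corollary with
$\mathbf f_0$ empty and $\mathbf f_i=(f_i)$. \qed

\begin{thebibliography}{ADHW}

\bibitem[ADH]{ADH} B. Adamczewski, T. Dreyfus and C. Hardouin,
\emph{Hypertranscendence and linear difference equations},
J. Amer. Math. Soc. 34 (2021), 475--503.

\bibitem[ADHW]{ADHW} B. Adamczewski, T. Dreyfus, C. Hardouin and M. Wibmer,
\emph{Algebraic independence and linear difference equations},
J. Eur. Math. Soc. 26 (2024), 1899--1932.

\bibitem[AF]{AF} B. Adamczewski and C. Faverjon,
\emph{Mahler's method in several variables and finite automata}, arXiv:2012.08283.

\bibitem[Be]{Be} J.-P. B\'ezivin,
\emph{Sur les propri\'et\'es arithm\'etiques d'une fonction enti\`ere},
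Math. Nachr. 190 (1998), 31--42.

\bibitem[BB]{BB} J.-P. B\'ezivin and A. Boutabaa,
\emph{Sur les \'equations fonctionnelles $p$-adiques aux $q$-diff\'erences},
Collect. Math. 43 (1992), 125--140.

\bibitem[BMZ]{BMZ} E. Bombieri, D. Masser and U. Zannier,
\emph{On unlikely intersections of complex varieties with tori},
Acta Arith. 133 (2008), 309--323.

\bibitem[Bou]{Bou} N. Bourbaki, \emph{Alg\`ebre, Chapitres 1 \`a 3}, Hermann, 1970.

\bibitem[BCZ]{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier,
\emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$},
Math. Z. 243 (2003), 79--84.

\bibitem[CZ]{CZ} P. Corvaja and U. Zannier,
\emph{A lower bound for the height of a rational function at $S$-unit points},
Monatsh. Math. 144 (2005), 203--224.

\bibitem[DV]{DV} L. Di Vizio,
\emph{An ultrametric version of the Maillet-Malgrange theorem for nonlinear $q$-difference
equations}, Proc. Amer. Math. Soc. 136 (2008), 2803--2814.

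\bibitem[Dw]{Dw} B. Dwork,
\emph{On the rationality of the zeta function of an algebraic variety},
Amer. J. Math. 82 (1960), 631--648.

\bibitem[Mal]{Mal} B. Malgrange, \emph{Sur le th\'eor\`eme de Maillet},
Asymptotic Anal. 2 (1989), 1--4.

\bibitem[Mau]{Mau} G. Maurin, \emph{Courbes alg\'ebriques et \'equations multiplicatives},
Math. Ann. 341 (2008), 789--824.

\bibitem[Mo]{Mo} A. Moriwaki,
\emph{Arithmetic height functions over finitely generated fields},
Invent. Math. 140 (2000), 101--142.

\bibitem[Os]{Os} A. Ostafe, \emph{On some extensions of the Ailon-Rudnick theorem},
Monatsh. Math. 181 (2016), 451--471.

\bibitem[SS]{SS} R. Sch\"afke and M. F. Singer,
\emph{Consistent systems of linear differential and difference equations},
J. Eur. Math. Soc. 21 (2019), 2751--2792.

\bibitem[Zh]{Zh} C. Zhang,
\emph{Sur un th\'eor\`eme du type de Maillet-Malgrange pour les \'equations
$q$-diff\'erences-diff\'erentielles}, Asymptot. Anal. 17 (1998), 309--314.

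\end{thebibliography}

\end{document}
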